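\documentclass[12pt,reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsthm,amssymb}
\usepackage[letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\arccot}{arccot}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Failure of the mirror Thomas-Yau conjecture]{Failure of the mirror Thomas-Yau conjecture on Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct two Galois conjugate polarized Calabi-Yau threefolds with a line bundle, such that the deformed Hermitian-Yang-Mills equation for the Ricci-flat metric is solvable on exactly one of them. So the mirror version of the Thomas-Yau conjecture is false for every algebraic notion of stability. The examples exist at arbitrarily large volume, and their phases are dense in the subcritical range.
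\end{abstract}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we ask whether algebraic geometry can decide the solvability of the deformed Hermitian-Yang-Mills equation on a Calabi-Yau manifold with its Ricci-flat metric. This equation was found in \cite{MMMS, LYZ} as the counterpart of the special Lagrangian equation under mirror symmetry. Let $\chi$ be a K\"ahler form on a compact connected manifold $X^n$. For a real (1,1)-form $\omega$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ with respect to $\chi$, put
\[Q_\chi(\omega)=\sum_{i=1}^{n}\arccot(\lambda_i)\in(0,n\pi).\]
For a holomorphic line bundle $L$, the problem is to find a smooth closed real (1,1)-form $\omega\in2\pi c_1(L)$ and a constant $\theta_0$, called the phase, such that
\begin{equation}
Q_\chi(\omega)=\theta_0.
\label{dHYM}
\end{equation}
Replacing $L$ by $L^{-1}$ changes $\theta_0$ to $n\pi-\theta_0$. Up to this symmetry, the phase is supercritical if $\theta_0<\pi$, critical if $\theta_0=\pi$, and subcritical if $\pi<\theta_0<(n-1)\pi$.

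Thomas and Yau \cite{Thomas, ThomasYau} predicted that stability governs the existence of special Lagrangian submanifolds. The mirror version of their conjecture says that (\ref{dHYM}) is solvable if and only if $L$ is stable in a suitable algebraic sense, which is expected to be related to Bridgeland stability \cite{CJY, CollinsYau, CollinsShi}. In the supercritical case, this was proved by G. Chen \cite{Chen} and sharpened by Chu-Lee-Takahashi \cite{CLT}. For the critical case, see \cite{FYZ, FLZZ}. However, if we fix a line bundle on a threefold and let the volume go to infinity, then the phase tends to $\frac{3\pi}{2}$. So the large volume regime of mirror symmetry is subcritical.

Several particular forms of the conjecture are known to fail. On surfaces, there are Bridgeland stable line bundles without solutions \cite{CollinsShi, CLSY}, but solvability is still equivalent to another algebraic condition. Outside the supercritical range, the explicit solutions in \cite{JacobSheu, COS} rule out some proposed numerical inequalities. Collins-Jacob-Yau \cite{CJY} suspected that the subcritical equation may behave badly, and its real analogue has singular solutions \cite{NV}. These results leave open whether the conjecture holds on Calabi-Yau manifolds for the right notion of stability. We prove that there is no such algebraic notion.

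\begin{definition}
Consider triples $(X,H,L)$, where $X$ is a smooth complex projective variety, $H$ is an ample line bundle and $L$ is a line bundle. A condition on such triples is called algebraic if it is preserved by base change along every field automorphism of $\mathbb{C}$.
\end{definition}

This is a very weak requirement. A field automorphism identifies the subvarieties, the coherent sheaves and the derived categories of the two varieties, and it preserves intersection numbers. So inequalities between intersection numbers on subvarieties or test configurations are algebraic conditions. So is the existence of a Bridgeland stability condition for which $L$ is stable and whose central charge is a given expression in intersection numbers.

\begin{theorem}
(Main Theorem) There exist a Zariski open set $T\subset\mathbb{C}\setminus\{0\}$ containing $1$ and a family $(X_t,H,L)$, $t\in T$, defined over $\mathbb{Q}$, of simply connected Calabi-Yau threefolds with an ample line bundle $H$ and a line bundle $L$, such that the following holds:

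Let $\chi_t\in2\pi c_1(H)$ be the Ricci-flat K\"ahler form on $X_t$. Let $j$ and $k\ge12$ be integers. Consider the equation (\ref{dHYM}) for the line bundle $L\otimes H^j$ and the metric $k\chi_t$.

(1) If $|j|>\frac{k}{\sqrt3}+4$, then it is solvable for every $t\in T$.

(2) For any compact set $T'\subset T$, there exists $k_0$ such that it is solvable whenever $t\in T'$, $k\ge k_0$ and $|j|\le k$.

(3) If $|j|<\frac{k}{\sqrt3}-3$, then there exists $t_0>0$ depending on $j,k$ such that it has no solution, of any phase, when $0<|t|<t_0$.
\label{Main-theorem}
\end{theorem}

\begin{corollary}
There exists a simply connected Calabi-Yau threefold over a real quadratic field, with a polarization and a line bundle, such that (\ref{dHYM}) for the Ricci-flat metric is solvable for exactly one of the two embeddings of the field into $\mathbb{C}$. So no algebraic condition is equivalent to solvability.

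The phases of such examples are dense in $(\pi,2\pi)$. For any $n>3$, their products with elliptic curves give Ricci-flat examples of dimension $n$ whose phases are dense in $(\pi,(n-1)\pi)$.
\label{Not-algebraic}
\end{corollary}

\begin{remark}
The new part of Theorem \ref{Main-theorem} is (3). Part (1) is an application of \cite{Chen}, and shows that the constant $\frac{1}{\sqrt3}=\cot(\frac{\pi}{3})$ is sharp. Part (2) is the standard large volume argument; see \cite{DMS} for a much more general result. We make no claim about the original conjecture for Lagrangian submanifolds, or about weak solutions of (\ref{dHYM}).
\end{remark}

Our strategy is to let $X_t$ degenerate to a variety with one canonical singularity, across which $H$ extends but $L$ does not. The key observation is that a phase in $(\pi,2\pi)$ bounds the middle eigenvalue $\lambda_2$ from both sides. Near the singularity, the lower bound gives a maximum principle and the upper bound restricts the Morse indices. These two facts contradict each other. The idea of playing an analytic obstruction near a special member of a family against an algebraic condition also appears in the recent counterexamples to Griffiths' conjecture \cite{DuXie, LiuWan}, with a different obstruction.

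The family is explicit:

\begin{definition}
Let $Y=\mathbb{P}^1\times\mathbb{P}^1$, with homogeneous coordinates $a,b\in\mathbb{C}^2$. Let $P\to Y$ be the bundle of lines in $\cO\oplus\cO(-1,-1)\oplus\cO(-1,-2)$, and let $H=\cO_P(1)$. The fiber coordinates are sections
\[w\in H^0(H),\quad p\in H^0(H(-1,-1)),\quad q\in H^0(H(-1,-2)).\]
Put $D=H^2(0,-1)$. Choose general sections
\[f\in H^0(Y,\cO(1,1)),\quad g\in H^0(Y,\cO(1,2)),\quad B\in H^0(P,D^2)\]
with rational coefficients. Let $v$ be the fiber coordinate on the total space of $D$. In this total space, define
\[X_t=\{pf+qg=tw,\ v^2=B\},\quad t\not=0.\]
Let $T$ be the set of $t\not=0$ such that $X_t$ is smooth. Let $L$ be the pullback of $\cO(2,3)$, and put
\[\omega_a=\ddb\log|a|^2,\quad\omega_b=\ddb\log|b|^2,\quad\beta=2\omega_a+3\omega_b\in2\pi c_1(L).\]
\label{Definition-family}
\end{definition}

We actually prove that there are not even approximate solutions:

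\begin{proposition}
Fix $c\in\mathbb{R}$, $\epsilon>0$ and a compact interval
\begin{equation}
I\subset(\pi,2\pi)\cap\big(2\arccot(c-3\epsilon),\ \pi+2\arccot(c+3\epsilon)\big).
\label{Window}
\end{equation}
If $t\not=0$ is small enough, then no smooth function $\varphi$ on $X_t$ satisfies
\begin{equation}
Q_{\chi_t}(c\chi_t+\epsilon\beta+\ddb\varphi)\in I\quad\text{at every point of }X_t.
\label{Phase-condition}
\end{equation}
\label{No-approximate-solution}
\end{proposition}

\begin{remark}
For example, let $k\ge12$ and let $t$ be small depending on $k$. Then for every Hermitian metric on $L$, the eigenvalues of its curvature with respect to $k\chi_t$ satisfy $|\sum_i\arctan(\lambda_i)|>\frac{\pi}{2}-\frac{7}{k}$ somewhere. For a solution, this quantity would be $O(\frac1k)$.
\end{remark}

Step 1 is to identify the limit of $X_t$:

\begin{proposition}
Over a small disc $\Delta$, the threefolds $X_t$ extend to a flat projective family $\cX\to\Delta$ such that $\cX$ is normal, $K_{\cX/\Delta}$ is trivial and $H$ extends to a relatively ample line bundle. The central fiber $X_0$ is normal, has trivial canonical sheaf and canonical singularities, and is smooth outside one point $o$.
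\label{Degeneration}
\end{proposition}

\begin{remark}
Proposition \ref{Degeneration} allows us to use the estimates of Rong-Zhang \cite{RongZhang}. We need no description of the Ricci-flat metrics near $o$.
\end{remark}

Step 2 is an \textit{a priori} estimate away from $o$:

\begin{proposition}
Let $c,\epsilon,I$ satisfy (\ref{Window}), and let $\mathcal{K}\subset\cX\setminus\{o\}$ be compact. Then there exists a constant $C_1$ such that for all small $t\not=0$, any smooth function $\varphi$ satisfying (\ref{Phase-condition}) and $\int_{X_t}\varphi\chi_t^3=0$ has $|\varphi|\le C_1$ on $\mathcal{K}\cap X_t$.
\label{A-priori-estimate}
\end{proposition}

\begin{remark}
The proof of Proposition \ref{A-priori-estimate} adapts the Alexandrov-Bakelman-Pucci method of B{\l}ocki \cite{Blocki} and Sz\'ekelyhidi \cite{Szekelyhidi}. It uses no concavity.
\end{remark}

Step 3 is to show that this estimate is incompatible with the bounds on the middle eigenvalue near $o$.

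Section 2 contains the proof of Proposition \ref{Degeneration}, and Section 3 contains the proof of Proposition \ref{A-priori-estimate}. Section 4 carries out Step 3, which gives Proposition \ref{No-approximate-solution}. Theorem \ref{Main-theorem} and Corollary \ref{Not-algebraic} are deduced in Section 5.

\section{The geometry part}

In this section, we prove Proposition \ref{Degeneration} and collect what we need about the metrics $\chi_t$.

Let $W_t=\{pf+qg=tw\}\subset P$ for $t\in\mathbb{C}$, and let $Y_0=\{p=q=0\}\subset P$. The sections $w$, $pa_ib_j$, $qa_ib_jb_l$ of $H$ define a morphism $P\to\mathbb{P}^{10}$. It contracts $Y_0$ to a point and embeds $P\setminus Y_0$. The canonical bundle of $P$ is $H^{-3}(0,1)$. So
\begin{equation}
K_P\otimes H\otimes D=\cO_P.
\label{Adjunction}
\end{equation}

The coefficient of $w^{4-i-j}p^iq^j$ in $B$ has bidegree $(i+j,i+2j-2)$ on $Y$. So
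\[B=qw^3B_1+p^2w^2B_2\quad\mathrm{mod}\ (pq,q^2,p^3),\]
where $B_1$ is a linear form in $a$ and $B_2$ is a quadratic form in $a$. The base locus of $|D^2|$ is $Y_0$, and so is the base locus of the linear system formed by the sections $pf+qg$. The word ``general'' in Definition \ref{Definition-family} means the following:

(A) $W_0\setminus Y_0$ is smooth, and $B$ cuts out smooth divisors on $W_0\setminus Y_0$ and on $W_1$.

(B) The curve $\{f=0\}\subset Y$ is smooth, $f,g,B_1$ have no common zero, and $B_1,B_2$ have no common zero.

By Bertini's theorem, these conditions hold on a non-empty Zariski open set of triples $(f,g,B)$. Such a set contains rational points.

For $t\not=0$, we have $W_t\cap Y_0=\emptyset$, and eliminating $w$ identifies $W_t$ with the Fano threefold $\mathbb{P}^1\times\mathbb{F}_1$. By (\ref{Adjunction}), $X_t$ is a double cover of $W_t$ branched along a divisor in $|-2K_{W_t}|$. By (A), the Zariski open set $T$ contains $1$. For $t\in T$, $K_{X_t}$ is trivial and $H$ is ample on $X_t$. The ramification divisor is ample in $X_t$ and is isomorphic to an ample divisor in $W_t$. So the Lefschetz theorem gives $\pi_1(X_t)=\pi_1(W_t)=1$.

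Choose $\Delta$ such that $\Delta\setminus\{0\}\subset T$. Let $\hat\cX\to\Delta$ be the family given by the two equations in Definition \ref{Definition-family}, including its fiber $\hat X_0$ over $t=0$. Since $B$ vanishes on $Y_0$, we regard $Y_0$ as a surface in $\hat X_0$.

\begin{lemma}
$\hat X_0$ is normal and has canonical singularities. Its singular locus is contained in the curve $\{fB_1=0\}\subset Y_0$.
\label{Canonical}
\end{lemma}

\begin{proof}
By (A), $\hat X_0\setminus Y_0$ is smooth. Near a point $y\in Y_0$, set $w=1$. Then the equations are
\[pf+qg=0,\qquad v^2=qU+p^2V,\]
where $U=B_1$ and $V=B_2$ along $Y_0$. There are three cases.

In the first case, $f(y)\not=0$. Eliminating $p$, we get $v^2=q(B_1+O(q))$. This is smooth if $B_1(y)\not=0$. Otherwise its quadratic part has rank $3$.

In the second case, $f(y)=0$ and $B_1(y)\not=0$. The second equation expresses $q$ as an element of the ideal $(v^2,p^2)$. Then the quadratic part of the first equation is the sum of $p\,df$ and a quadratic form in $v,p$. Since $df(y)\not=0$, it has rank at least $2$.

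In the third case, $f(y)=B_1(y)=0$. By (B), $g(y)B_2(y)\not=0$. Eliminating $q$, we get $v^2=p^2V-pfU/g$. Its quadratic part $v^2-B_2(y)p^2$ has rank $2$.

So the singular locus lies in the stated curve, and every singular point is analytically of the form $z_1z_2=h(z_3,z_4)$. Here $h\not\equiv0$ because the singular locus has dimension at most $1$. Thus the singularities are compound Du Val. In particular, they are normal and canonical \cite{Reid}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Degeneration}]
The space $\hat\cX$ is a local complete intersection and all fibers have dimension $3$. So it is flat over $\Delta$. It is normal by Lemma \ref{Canonical} and Serre's criterion, and its canonical bundle is trivial by (\ref{Adjunction}). Let
\[\hat\cX\xrightarrow{\ \mu\ }\cX\longrightarrow\mathbb{P}^{10}\times\Delta\]
be the Stein factorization. Then $\cX$ is normal and flat over $\Delta$, and $H$ descends to a relatively ample line bundle. The map $\mu$ contracts $Y_0$ to a point $o$ and is an isomorphism elsewhere. Since $Y_0$ has codimension $2$ in $\hat\cX$, $K_{\cX/\Delta}$ is trivial.

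The variety $\hat X_0$ has canonical, hence rational, singularities and trivial canonical sheaf. So $R^1\mu_*\cO_{\hat X_0}=0$ by the Grauert-Riemenschneider theorem (see \cite{KollarMori}). It follows that multiplication by $t$ is surjective on $R^1\mu_*\cO_{\hat\cX}$. This sheaf is supported at $o$, so it vanishes by Nakayama's lemma. Therefore $\cO_{X_0}=\cO_\cX/t\cO_\cX=\mu_*\cO_{\hat X_0}$, and $X_0$ is normal. The nowhere vanishing 3-form on $X_0\setminus\{o\}$ extends holomorphically to any resolution of $\hat X_0$ by Lemma \ref{Canonical}. So $K_{X_0}$ is trivial and $X_0$ has canonical singularities.
\end{proof}

The following result is Theorem 1.4 of \cite{RongZhang} together with the $C^0$ estimate in Section 3 there. For the $C^0$ estimate, see also \cite{DGG}.

\begin{theorem}
(Rong-Zhang) Let $\cX\to\Delta$ be a projective smoothing, with $K_{\cX/\Delta}$ trivial, of a Calabi-Yau variety $X_0$ with canonical singularities. Let $\omega$ be the curvature of a Fubini-Study metric on a relatively ample line bundle. For $t\not=0$, write the Ricci-flat form as $\chi_t=\omega|_{X_t}+\ddb\rho_t$ with $\sup\rho_t=0$. Then $\sup|\rho_t|$ and the diameter of $(X_t,\chi_t)$ stay bounded as $t\to0$. Moreover, $\chi_t$ converges to a K\"ahler metric on the regular part of $X_0$, smoothly on compact subsets.
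\label{Rong-Zhang}
\end{theorem}

Now we define some functions on $P$ and pull them back to $X_t$:
\[u_1=\log\frac{|p|^2|a|^2|b|^2}{|w|^2},\quad u_2=\log\frac{|q|^2|a|^2|b|^4}{|w|^2},\quad r=\log(e^{u_1}+e^{u_2}).\]
Wherever these functions are finite,
\begin{equation}
\ddb u_1=\omega_a+\omega_b,\quad\ddb u_2=\omega_a+2\omega_b,\quad\ddb r\ge\omega_a+\omega_b\ge\tfrac13\beta.
\label{Levi-forms}
\end{equation}
The function $r:\cX\to[-\infty,+\infty]$ is continuous. It equals $-\infty$ only at $o$, and $+\infty$ only on $\{w=0\}$.

The form $\omega_H=\ddb\log(1+e^r)$ extends to the pullback of a Fubini-Study form on $\mathbb{P}^{10}$. Two continuous metrics on $H$ over $\cX$ have locally bounded ratio. So by Theorem \ref{Rong-Zhang}, for small $t\not=0$ we can write
\[\chi_t=\omega_H+\ddb\rho_t,\qquad|\rho_t|\le C_2,\]
with $C_2$ independent of $t$. Define
\[\Phi=\rho_t+\log(1+e^r),\qquad\Psi=r-\Phi=-\log(1+e^{-r})-\rho_t.\]
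Then $\ddb\Phi=\chi_t$ on $X_t\cap\{w\not=0\}$, and $\Phi$ is bounded on $\{r\le1\}$ uniformly in $t$. The function $\Psi$ is smooth on the whole of $X_t$, and by (\ref{Levi-forms}),
\begin{equation}
\ddb\Psi\ge\tfrac13\beta-\chi_t.
\label{Psi}
\end{equation}

\section{The analysis part}

In this section, we prove Proposition \ref{A-priori-estimate}. Here and in Section 4, $t\not=0$ is small, $\chi=\chi_t$, and $\varphi$ satisfies (\ref{Phase-condition}) and $\int_{X_t}\varphi\chi^3=0$. All constants may depend on $c,\epsilon,I$, but not on $t$ or $\varphi$. Put
\[\tau=\epsilon\beta+\ddb\varphi.\]
Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of $c\chi+\tau$, and let $\theta_i=\arccot(\lambda_i)$.

\begin{lemma}
There exist constants $C_3,C_4$ such that

(1) both $C_3\chi+\tau$ and $C_3\chi-\tau$ have at least two positive eigenvalues at every point;

(2) $\int_{X_t}|\varphi|\chi^3\le C_4$.
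\label{Middle-eigenvalue}
\end{lemma}

\begin{proof}
(1) Let $Q=\theta_1+\theta_2+\theta_3$. Since $0<\theta_1\le\theta_2\le\theta_3<\pi$, we have
\[\frac{Q-\pi}{2}<\theta_2<\frac{Q}{2}.\]
As $I$ is a compact subset of $(\pi,2\pi)$, this bounds $|\lambda_2|$. Choose $C_3$ such that $|\lambda_2-c|<C_3$ everywhere.

(2) On $I$, the function $-\sin$ has a positive lower bound. Moreover,
\[\int_{X_t}(-\sin Q)\prod_{i=1}^{3}\sqrt{1+\lambda_i^2}\,\chi^3=-\mathrm{Im}\int_{X_t}(c\chi+\epsilon\beta+\sqrt{-1}\chi)^3,\]
and the right hand side is independent of $t$. So $\int_{X_t}|\lambda_i|\chi^3$ is bounded. Since $\beta\ge0$ and $\int_{X_t}\beta\wedge\chi^2$ is independent of $t$, we get a bound for $\int_{X_t}|\Delta_\chi\varphi|\chi^3$.

The manifolds $(X_t,\chi)$ are Ricci-flat with fixed volume and bounded diameter. So their Green functions, normalized to have integral zero, have a uniform lower bound by Theorem 3.2 of \cite{BandoMabuchi}. Hence they are uniformly bounded in $L^1$ in each variable. Now (2) follows from Green's formula.
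\end{proof}

By (\ref{Window}), we can fix $\eta'>\eta>3\epsilon$ such that
\begin{equation}
2\arccot(c-\eta')<\min I,\qquad\max I<\pi+2\arccot(c+\eta').
\label{Eta}
\end{equation}
For each sign, define
\[F_\pm=\pm\varphi+\eta\Psi,\qquad M_\pm=\max_{X_t}F_\pm.\]
By (\ref{Psi}) and $\beta\ge0$,
\begin{equation}
\ddb F_\pm\ge\pm\tau-\eta\chi.
\label{F-inequality}
\end{equation}

\begin{lemma}
There exists a constant $C_5$ such that $r\ge-C_5$ at every maximum point of $F_\pm$.
\label{Location}
\end{lemma}

\begin{proof}
By (\ref{Levi-forms}), on the compact set $X_t\cap\{r\le1\}$,
\[\ddb(\pm\varphi+3\epsilon r+C_3\Phi)\ge C_3\chi\pm\tau.\]
By Lemma \ref{Middle-eigenvalue} (1), the maximum of $\pm\varphi+3\epsilon r+C_3\Phi$ on this set is attained on $\{r=1\}$. Since $\Phi=r-\Psi$ is uniformly bounded on $\{r\le1\}$, there exist constants $C_6,C_7$ such that on this set,
\[F_\pm\le\max_{r=1}(\pm\varphi)+(\eta-3\epsilon)r+C_6\le M_\pm+(\eta-3\epsilon)r+C_7.\]
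The lemma follows because $\eta>3\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{A-priori-estimate}]
We have $\pm\varphi\le M_\pm-\eta\Psi$, and $\Psi$ is uniformly bounded on $\mathcal{K}$. So it is enough to bound $M_\pm$ from above.

Let $x$ be a maximum point of $F_\pm$. By Lemma \ref{Location}, it lies in a fixed compact subset of $\cX\setminus\{o\}$, where $\cX\to\Delta$ is a submersion. By Theorem \ref{Rong-Zhang}, there is a holomorphic coordinate ball $\{|z|\le1\}\subset X_t$ centered at $x$ on which
\[C_8^{-1}\chi\le\ddb|z|^2\le C_8\chi,\]
and on which $\beta$, $\Psi$ and $\ddb\Psi$ are uniformly bounded. Put
\[\kappa=\frac{\eta'-\eta}{C_8},\qquad h=M_\pm-F_\pm+\kappa|z|^2.\]
Then $h(0)=0$, and $h\ge\kappa$ on $\{|z|=1\}$.

Let $\Gamma$ be the set of interior points at which an affine function with gradient of length at most $\frac{\kappa}{2}$ touches $h$ from below on the whole ball. Every vector of length at most $\frac{\kappa}{2}$ occurs as such a gradient. So the area formula gives
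\begin{equation}
\int_\Gamma\det(\nabla^2h)\ge\mathrm{Vol}\big(\{|z|\le\tfrac{\kappa}{2}\}\big),
\label{ABP}
\end{equation}
where $\nabla^2h$ is the real Euclidean Hessian. On $\Gamma$, we have $h\le\frac{\kappa}{2}$ and $\nabla^2h\ge0$. So (\ref{F-inequality}) gives $\pm\tau\le\eta'\chi$ on $\Gamma$.

For the sign $+$, this means that $\theta_i\ge\arccot(c+\eta')$ for all $i$. Then by (\ref{Eta}),
\[\theta_i\le\max I-2\arccot(c+\eta')<\pi.\]
For the sign $-$, it means that $\theta_i\le\arccot(c-\eta')$ for all $i$. Then by (\ref{Eta}),
\[\theta_i\ge\min I-2\arccot(c-\eta')>0.\]
In both cases, $\tau$ is uniformly bounded on $\Gamma$, and so is $\ddb h$. Thus $\nabla^2h$ is non-negative with bounded trace on $\Gamma$. By (\ref{ABP}), $\int_\Gamma\chi^3\ge\epsilon_9$ for a constant $\epsilon_9>0$. Since $h\le\frac{\kappa}{2}$ on $\Gamma$, we also have $\pm\varphi\ge M_\pm-C_{10}$ there for a constant $C_{10}$. By Lemma \ref{Middle-eigenvalue} (2), $M_\pm\le C_{10}+C_4/\epsilon_9$.
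\end{proof}

\section{Middle eigenvalue as an obstruction}

In this section, we prove Proposition \ref{No-approximate-solution}. By Proposition \ref{A-priori-estimate}, we may assume that
\begin{equation}
|\varphi|\le C_1\quad\text{on }X_t\cap\{r\ge-2\}.
\label{Outer-bound}
\end{equation}
On $X_t\cap\{wpq\not=0\}$, define
\[G=-\varphi-\epsilon(u_1+u_2)+C_3\Phi.\]
By (\ref{Levi-forms}), $\ddb(u_1+u_2)=\beta$. So
\begin{equation}
\ddb G=C_3\chi-\tau.
\label{Levi-G}
\end{equation}

We first use the lower bound for the middle eigenvalue:

\begin{lemma}
There exists a constant $C_{11}$ such that $G\ge-\frac{\epsilon}{3}u_1-C_{11}$ on $\{r\le1,\ pq\not=0\}$.
\label{Lower-bound}
\end{lemma}

\begin{proof}
Consider the functions
\[\varphi+\tfrac32\epsilon u_2+C_3\Phi\qquad\text{and}\qquad\varphi+2\epsilon u_1+C_3\Phi\]
on the compact set $X_t\cap\{r\le1\}$. They are continuous with values in $[-\infty,+\infty)$. Where they are finite, their Levi forms are
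\[C_3\chi+\tau-\tfrac{\epsilon}{2}\omega_a\qquad\text{and}\qquad C_3\chi+\tau-\epsilon\omega_b.\]
The forms $\omega_a$ and $\omega_b$ have rank at most $1$. So at a maximum point in $\{r<1\}$, the form $C_3\chi+\tau$ would be non-positive on a complex 2-plane. This contradicts Lemma \ref{Middle-eigenvalue} (1). Hence both maxima are attained on $\{r=1\}$, where $u_1,u_2\le1$ and (\ref{Outer-bound}) holds. So for a constant $C_{12}$,
\[\varphi+\tfrac32\epsilon u_2\le C_{12},\qquad\varphi+2\epsilon u_1\le C_{12}\qquad\text{on }\{r\le1\}.\]
Adding these with weights $\frac23$ and $\frac13$, we get $\varphi+\frac23\epsilon u_1+\epsilon u_2\le C_{12}$. This proves the lemma because $\Phi$ is bounded.
\end{proof}

The upper bound for the middle eigenvalue enters through the next lemma:

\begin{lemma}
Let $r_1,r_2$ be smooth plurisubharmonic functions on a complex threefold such that $\{r_1\le0,\ r_2\le0\}$ is compact. Put $\Omega=\{r_1<0,\ r_2<0\}$. Let $G$ be a smooth function on the threefold whose Levi form has at least two positive eigenvalues everywhere. Let $\gamma$ be a continuous path defined on $[0,1]$ such that
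\[\gamma((0,1))\subset\Omega,\qquad r_2(\gamma(0))=r_1(\gamma(1))=0,\qquad r_1+r_2<-3\ \text{along}\ \gamma.\]
Then
\[\min_\gamma G\le\sup\{G(x):-1\le r_1(x)\le0,\ -1\le r_2(x)\le0\}.\]
\label{Morse}
\end{lemma}

\begin{remark}
The proof is the Morse-theoretic argument of Andreotti-Frankel \cite{AndreottiFrankel}, which Ottem \cite{Ottem} used to obstruct partially positive metrics on line bundles. The conflict between Lemma \ref{Lower-bound} and Lemma \ref{Morse} reflects the fact, due to Diederich-Forn{\ae}ss \cite{DiederichFornaess}, that a maximum of partially convex functions cannot always be smoothed.
\end{remark}

\begin{proof}[Proof of Lemma \ref{Morse}]
Suppose that the inequality fails, and let $\ell$ be a real number strictly between its two sides. By Sard's theorem, we can choose $s$ close to $0$ and $s'$ close to $-1$ such that $s$ is a regular value of $r_1-r_2$ and
\[Z=\{r_1-r_2=s,\ r_1+r_2\le s'\}\]
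is a compact real 5-manifold with boundary in $\Omega$. On $\partial Z$, both $r_1$ and $r_2$ are close to $-\frac12$. So $G<\ell$ on $\partial Z$.

For $\delta>0$, the function
\[G_\delta=G-\frac{\delta}{r_1}-\frac{\delta}{r_2}\]
is an exhaustion of $\Omega$. Since $-1/r_i$ is plurisubharmonic on $\Omega$, the Levi form of $G_\delta$ has at least two positive eigenvalues. For small $\delta$, we have $G_\delta<\ell$ on $\partial Z$ and $G_\delta>\ell$ on $\gamma((0,1))$. After a small perturbation which keeps these properties, we may assume that $G_\delta$ is a Morse function and that $\ell$ is a regular value.

A real subspace of $\mathbb{C}^3$ of dimension at least $5$ contains a complex 2-plane. So at a critical point of index at least $5$, the Levi form would be negative on a complex 2-plane, which is impossible. Therefore, up to homotopy, $\Omega$ is obtained from $\Omega_\ell=\{G_\delta\le\ell\}$ by attaching cells of dimension at most $4$. In particular,
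\begin{equation}
H_5(\Omega,\Omega_\ell;\mathbb{Z}/2)=0.
\label{Vanishing}
\end{equation}

On the other hand, $\gamma:(0,1)\to\Omega$ is a proper map whose image is disjoint from $\Omega_\ell$. So the mod 2 intersection number with $\gamma$ is well defined on the group in (\ref{Vanishing}). The function $r_1-r_2$ is less than $-3$ at $\gamma(0)$ and greater than $3$ at $\gamma(1)$. Since $r_1+r_2<-3$ along $\gamma$, the path meets $\{r_1-r_2=s\}$ only in the interior of $Z$. Thus the relative class $[Z]$ has intersection number $1$ with $\gamma$. This contradicts (\ref{Vanishing}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{No-approximate-solution}]
Suppose that $\varphi$ exists, and normalize it as in Section 3. We apply Lemma \ref{Morse} to the threefold $X_t\cap\{wpq\not=0\}$, the function $G$ above, and
\[r_1=u_2-u_1,\qquad r_2=2u_1-u_2.\]
By (\ref{Levi-G}) and Lemma \ref{Middle-eigenvalue} (1), $G$ satisfies the assumption. By (\ref{Levi-forms}), $\ddb r_1=\omega_b\ge0$ and $\ddb r_2=\omega_a\ge0$. Note that
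\[u_1=r_1+r_2,\qquad u_2=2r_1+r_2.\]

First we check the compactness. On $\{r_1\le0,\ r_2\le0\}$, we have $u_2\le u_1\le0$. So the equation $pf+qg=tw$ gives $|t|\le C_{13}e^{u_1/2}$ there for a constant $C_{13}$. Thus, for fixed $t$, the sum $r_1+r_2$ is bounded from below. Hence $r_1,r_2,u_1,u_2$ are all bounded on this set, and it is compact.

Next we construct the path. Fix a point $(a,b)$ with $|a|=|b|=1$ at which $fg\not=0$. Over this point, $W_t$ contains the segment
\[w=1,\qquad p=\frac{(1-s)t}{f(a,b)},\qquad q=\frac{st}{g(a,b)},\qquad 0<s<1.\]
We lift it to $X_t$ by choosing a continuous square root of $B$ along it. Up to additive constants independent of $s$ and $t$,
\[r_1=2\log\frac{s}{1-s},\qquad r_2=2\log\frac{(1-s)^2|t|}{s}.\]
So $r_1$ increases from $-\infty$ to $+\infty$, and $r_2$ decreases from $+\infty$ to $-\infty$. Moreover, for a constant $C_{14}$,
\[u_1,u_2\le2\log|t|+C_{14}\]
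along the segment. When $t$ is small, this implies that $r\le1$ and $r_1+r_2<-3$. So the zero of $r_2$ comes before the zero of $r_1$, and the part $\gamma$ between these two zeros is a path as in Lemma \ref{Morse}.

Finally, on $\{-1\le r_1\le0,\ -1\le r_2\le0\}$, we have $-2\le u_1\le0$ and $-3\le u_2\le0$, so $-2\le r\le1$. By (\ref{Outer-bound}), $G\le C_{15}$ there for a constant $C_{15}$. Now Lemma \ref{Lower-bound} and Lemma \ref{Morse} give
\[\frac{2\epsilon}{3}\log\frac{1}{|t|}-\frac{\epsilon}{3}C_{14}-C_{11}\le\min_\gamma G\le C_{15}.\]
This is false when $t$ is small enough.
\end{proof}

\section{Finish of proof}

In this section, we prove Theorem \ref{Main-theorem} and Corollary \ref{Not-algebraic}. Put $c=\frac{j}{k}$ and $\epsilon=\frac1k\le\frac{1}{12}$. After dividing by $k$ and using the $\partial\bar\partial$-lemma, the equation in Theorem \ref{Main-theorem} becomes
\begin{equation}
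Q_{\chi_t}(c\chi_t+\epsilon\beta+\ddb\varphi)=\theta_0.
\label{Rescaled}
\end{equation}

We start with (3). Define $\theta_-=\arccot(c+3\epsilon)$ and $\theta_+=\arccot(c-3\epsilon)$. By assumption, $|c|+3\epsilon<\frac{1}{\sqrt3}$. So
\[\frac{\pi}{3}<\theta_-<\theta_+<\frac{2\pi}{3},\qquad\theta_+-\theta_-\le6\epsilon\le\frac12.\]
It follows that $3\theta_--2\theta_+\ge\theta_--1>0$ and $3\theta_+-2\theta_-\le\theta_++1<\pi$. In other words, the interval $I=[3\theta_-,3\theta_+]$ satisfies (\ref{Window}).

Suppose that $\varphi$ solves (\ref{Rescaled}) for some $\theta_0$. By (\ref{Psi}), at a maximum point of $\pm\varphi+3\epsilon\Psi$, we have
\[\pm(\epsilon\beta+\ddb\varphi)\le3\epsilon\chi_t.\]
The sign $+$ gives $\theta_0\ge3\theta_-$, and the sign $-$ gives $\theta_0\le3\theta_+$. So $\theta_0\in I$. By Proposition \ref{No-approximate-solution}, this is impossible for small $t$.

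For (2), we regard $t\in T$, $c\in[-1,1]$ and $\epsilon$ as continuous parameters. By the implicit function theorem and the uniqueness of Ricci-flat metrics, $\chi_t$ depends smoothly on $t\in T$. When $\epsilon=0$, (\ref{Rescaled}) has the solution $(\varphi,\theta_0)=(0,3\arccot(c))$. The linearization at this solution is
\[(\dot\varphi,\dot\theta_0)\mapsto-\frac{\mathrm{tr}_{\chi_t}(\ddb\dot\varphi)}{1+c^2}-\dot\theta_0,\]
which is an isomorphism from $(C^{2,\alpha}/\mathbb{R})\times\mathbb{R}$ to $C^{\alpha}$. By the implicit function theorem and the compactness of $T'\times[-1,1]$, (\ref{Rescaled}) is solvable for all $(t,c)$ in this set once $\epsilon$ is small. The solutions are smooth by elliptic regularity.

For (1), we use two results of \cite{Chen}. Assume that $\int_X(\omega+\sqrt{-1}\chi)^n$ has argument $\theta_0\in(0,\pi)$. By Proposition 1.6 there, the class of $\omega$ contains a solution with phase $\theta_0$ if at every point, $Q_\chi(\omega)<\pi$ and the sum of any $n-1$ of the angles $\arccot(\lambda_i)$ is less than $\theta_0$. By Theorem 1.1 there, applied to the test family $\omega+s\chi$, the existence of such a solution depends only on the classes $[\omega]$ and $[\chi]$.

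Fix $t\in T$. By (\ref{Levi-forms}), $\ddb r$ extends to a smooth form on $X_t$ in the class $2\pi c_1(H)$ which is at least $\frac13\beta$. So $\chi'=\frac34\ddb r+\frac14\chi_t$ is a K\"ahler form in $[\chi_t]$ with $0\le\beta\le4\chi'$. Let $\omega=\pm(c\chi'+\epsilon\beta)$, with the sign of $j$. Its eigenvalues with respect to $\chi'$ lie in an interval $[c',c'+4\epsilon]$ with $c'>\frac{1}{\sqrt3}$. Put $\theta'=\arccot(c'+4\epsilon)$ and $\theta''=\arccot(c')<\frac{\pi}{3}$. Then $Q_{\chi'}(\omega)$ takes values in $[3\theta',3\theta'']\subset(0,\pi)$. So the argument $\theta_0$ of $\int_{X_t}(\omega+\sqrt{-1}\chi')^3$ lies in the same interval. The derivative of $\log\arccot$ has absolute value at most $1$, so
\[2\theta''\le2e^{4\epsilon}\theta'<3\theta'\le\theta_0.\]
The first result gives a solution for $\chi'$, and then the second one gives a solution for $\chi_t$. This completes the proof of Theorem \ref{Main-theorem}.

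It remains to prove Corollary \ref{Not-algebraic}. Let $T'\subset T$ be a compact neighborhood of $1$. Fix any $k\ge\max\{k_0,12\}$ and any $j$ with $|j|<\frac{k}{\sqrt3}-3$. Choose a positive rational number $d$ which is not a square and is so close to $\frac14$ that
\[t_+=\tfrac12+\sqrt d\in T',\qquad t_-=\tfrac12-\sqrt d\in T,\qquad|t_-|<t_0.\]
The two triples $(X_{t_\pm},H^k,L\otimes H^j)$ come from one triple over $\mathbb{Q}(\sqrt d)$ by the two embeddings of this field. By Theorem \ref{Main-theorem}, the equation is solvable on $X_{t_+}$ and is not solvable on $X_{t_-}$. Any automorphism of $\mathbb{C}$ sending $\sqrt d$ to $-\sqrt d$ exchanges the two triples. So no algebraic condition distinguishes them. The phase of the solution is $3\arccot(\frac jk)+O(\frac1k)$, and these numbers are dense in $(\pi,2\pi)$.

For $n>3$, let $E$ be an elliptic curve over $\mathbb{Q}$ with a line bundle $A$ of degree $1$. On $X_{t_\pm}\times E^{n-3}$, take the polarization $H^k\boxtimes A^k\boxtimes\dots\boxtimes A^k$ and the line bundle $(L\otimes H^j)\boxtimes A^l\boxtimes\dots\boxtimes A^l$, where $l\in\mathbb{Z}$. The Ricci-flat metric is a product. A solution on $X_{t_+}$ gives a product solution, whose phase is larger by $(n-3)\arccot(\frac lk)$. These phases are dense in $(\pi,(n-1)\pi)$.

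Conversely, the potentials of two solutions with the same phase differ by a function which satisfies a linear elliptic equation without lower order terms. By the strong maximum principle, the two solutions coincide. So any solution on $X_{t_-}\times E^{n-3}$ is invariant under translations of $E^{n-3}$. After averaging its potential, we see that it is the sum of a flat form on $E^{n-3}$ and a solution on $X_{t_-}$. The latter does not exist. This completes the proof of Corollary \ref{Not-algebraic}.

\end{document}
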